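\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\operatorname{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Stable Blind Deconvolution and Fourier Phase Retrieval\\ in Polynomial Time via Convex Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the recovery of two $d$-dimensional arrays, $d\ge2$, from the entrywise product of their twice oversampled Fourier transforms. This is blind deconvolution, and it contains Fourier phase retrieval as a special case. The measurements are deterministic, and no signs, masks, supports or initial guess are given. We show that a polynomial-time algorithm, built on univariate root finding and one convex program, tolerates inverse-polynomial adversarial noise and amplifies it only polynomially. The guarantee holds with high probability for arbitrary real or complex arrays, on any supports not contained in a line, after a small random perturbation of their entries. For Gaussian images of side length $2n+1$ and inverse-polynomial noise, a second convex program reduces the amplification to $n^{1/2+o(1)}$, and the exponent $1/2$ is optimal.
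\end{abstract}

\section{Introduction}

We study the bilinear inverse problem of finding arrays $h$ and $m$, indexed by $\Lambda=\{-n,\dots,n\}^d$, from observations
\begin{equation}\label{eq:model}
y=Bh\odot Bm+\xi .
\end{equation}
Here $\odot$ is the entrywise product, $\xi$ is noise, and $B\in\C^{L\times K}$ is the Fourier matrix
\[
B_{\ell\alpha}=\exp\Big(\frac{2\pi i\,\ell\cdot\alpha}{4n+1}\Big),\qquad \ell\in\{0,\dots,4n\}^d,\quad\alpha\in\Lambda .
\]
Thus $K=(2n+1)^d$ and $L=(4n+1)^d\le2^dK$. The noiseless data are the Fourier transform of the convolution $f=h*m$, so \eqref{eq:model} is blind deconvolution. If $m$ is the conjugate reflection $h^*$, given by $h^*_\alpha=\overline{h_{-\alpha}}$, then $y=|Bh|^2+\xi$. This is the phase retrieval problem of diffraction imaging.

The data cannot determine the scale, position or order of the factors. We therefore measure error by
\[
\dist(h,\hat h)=\min_{c\in\C,\ \beta\in\Z^d}\frac{\|h-c\,\hat h(\cdot-\beta)\|_2}{\|h\|_2}
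\]
and allow the two outputs to be exchanged. In phase retrieval, the modulus of the scale is then read from $f_0=\|h\|_2^2$.

Aghasi, Ahmed, Hand and Joshi \cite{AAHJ} recover sparse vectors from an entrywise product by a convex program that needs no initialization. They assume Gaussian dictionaries and known signs, and they ask for methods that do without signs and for an analysis of deterministic dictionaries. The same gap runs through the field. The guarantees mostly concern randomized measurements, whereas a blurred photograph or a diffraction pattern is described by \eqref{eq:model}. For $d\ge2$ it has been known for over forty years that generic noiseless data determine the solution. To our knowledge, no efficient algorithm has been shown to tolerate inverse-polynomial noise for generic images.

The main contribution of this paper is such a guarantee, in the framework of smoothed analysis \cite{ST}. Let $\Omega\subset\Lambda$ be a set that is not contained in a line, and let $0<\sigma\le1$. We call a random array $h$ \emph{$\sigma$-perturbed on $\Omega$} if
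\begin{itemize}
\item it vanishes outside $\Omega$, and its entries are independent with $|h_\alpha|\le1$;
\item for $\alpha\in\Omega$, the law of $\Re h_\alpha$ given $\Im h_\alpha$ has a density bounded by $1/\sigma$.
\end{itemize}
For example, take any array on $\Omega$ with entries of modulus at most $1/2$, and add independent uniform variables on $[0,\sigma]$, where $\sigma\le1/2$. Real, nonnegative, sparse and dense arrays are all allowed.

\subsection{Convex program and main results}

Identify a two-dimensional array $p$ with the function $p(\zeta)=\sum_\alpha p_\alpha\e^{\alpha\cdot\zeta}$, so that convolution becomes multiplication. Ruppert's operator \cite{Rup,Gao} is
\begin{equation}\label{eq:ruppert}
\cR_f(P,Q)=f(\partial_2P-\partial_1Q)-P\partial_2f+Q\partial_1f
=f^2\Big(\partial_2\frac Pf-\partial_1\frac Qf\Big).
\end{equation}
It is linear in $(P,Q)$. If $f=hm$, it annihilates $(P,Q)=c_1m\nabla h+c_2h\nabla m$. For this pair the residue $P/\partial_1f$ equals $c_1$ at the zeros of $h$ and $c_2$ at the zeros of $m$. Residues therefore tell which factor each zero belongs to.

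Let $\tilde f$ be the observed convolution, let $\Delta$ be its Newton polygon after thresholding, and let $\tilde a_1,\dots,\tilde a_k$ be its zeros on a fixed line. The convex program is
\begin{equation}\label{eq:program}
\begin{aligned}
&\underset{P,Q\in\C^{\Delta\cap\Z^2}}{\text{minimize}}&&\|\cR_{\tilde f}(P,Q)\|_1+\tau\big(\|P\|_1+\|Q\|_1\big)\\
&\text{subject to}&&\Re\tilde r_1\ge1,\qquad \Re\sum_{j=1}^k\tilde r_j\le\tfrac12,\qquad\text{where }\tilde r_j=\frac{P(\tilde a_j)}{\partial_1\tilde f(\tilde a_j)} .
\end{aligned}
\end{equation}
The signs of the numbers $\Re\tilde r_j$ split the zeros between the factors. Section~\ref{sec:alg} lists the steps, including the reduction from $d$ dimensions to two.

\begin{theorem}[Noisy recovery]\label{thm:main}
For each $d\ge2$ there is a constant $C$ with the following property. Let $n\ge1$, let $\sigma,\delta\in(0,1]$, and set $T=2n/(\sigma\delta)$ and $\tau=T^{-2C}$. Let $h$ be $\sigma$-perturbed on $\Omega_h$. Let $m$ be either an independent $\sigma$-perturbed array on $\Omega_m$, or $m=h^*$. With probability at least $1-\delta$, for every $\xi$ with $\|\xi\|_\infty\le\tau$, Steps 1--4 of Section~\ref{sec:alg} return, in some order, arrays $\hat h,\hat m$ with
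\[
\dist(h,\hat h)+\dist(m,\hat m)\le T^{C}\|\xi\|_\infty .
\]
The algorithm is deterministic, runs in polynomial time, and is given only $y$ and $\tau$.
\end{theorem}

The noise may depend on $h$ and $m$, so small multiplicative noise as in \cite{AAHJ} is included. Our second result finds the true amplification for random images. There a typical measurement has size $K$, so the relative noise level is $\|\xi\|_\infty/K$.

\begin{theorem}[Optimal amplification]\label{thm:sharp}
Let $d=2$. Let $h$ have i.i.d.\ standard complex Gaussian entries on $\Lambda$, and let $m$ be an independent copy of $h$ or $m=h^*$. There is an absolute constant $C'$ such that, for every $\eps>0$, the following hold with probability tending to one as $n\to\infty$, for all $0<\eta\le n^{-C'}$.
\begin{enumerate}
\item[(a)] Whenever $\|\xi\|_\infty\le K\eta$, Steps 1--5 return, in some order, $\hat h,\hat m$ with
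\[\dist(h,\hat h)+\dist(m,\hat m)\le n^{1/2+\eps}\eta .\]
\item[(b)] There are arrays $h',m'$ on $\Lambda$, with $m'=(h')^*$ if $m=h^*$, such that
\[
\|Bh'\odot Bm'-Bh\odot Bm\|_\infty\le K\eta,\qquad
\min\{\dist(h,h'),\dist(h,m')\}\ge n^{1/2-\eps}\eta .
\]
\end{enumerate}
\end{theorem}

The two pairs in (b) can produce the same noisy data, so no method achieves an exponent below $1/2$ on both.

\subsection{Prior art for bilinear inverse problems}

Efficient recovery is well understood when the measurements are randomized. Examples are blind deconvolution with a Gaussian subspace \cite{ARR}, the sparse problem with known signs \cite{AAHJ}, and phase retrieval with random masks \cite{CLS,HL}. For plain Fourier data, guarantees use special structure, such as a very sparse random support \cite{JOH} or a dominant pixel \cite{BTDE}.

Generic uniqueness for $d\ge2$ follows from the irreducibility of multivariate polynomials \cite{BS,Hayes}. Lane and Bates \cite{LB} and Izraelevitz and Lim \cite{IL} turned this into noiseless algorithms that separate the zero sets of the factors. Kogan, Eldar and Oron \cite{KEO} treat the two-dimensional problem as a one-dimensional one with extra constraints. The operator \eqref{eq:ruppert} is due to Ruppert \cite{Rup}. Gao \cite{Gao} used it for exact factorization, and \cite{GKMYZ} used it for approximate factorization. Our algorithm is assembled from these ideas.

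What is new is the quantitative analysis. Wu and Zeng \cite{WZ} show that numerical factorization is locally Lipschitz, with a condition number that depends on the input. Barnett, Epstein, Greengard and Magland \cite{BEGM} show that phase retrieval can be extremely ill conditioned. We prove that a small perturbation of any input makes the noise tolerance inverse polynomial and the amplification polynomial. The key point is that the zero curve of a perturbed array has no thin necks. That step follows Yomdin's quantitative Sard theorem \cite{Yom}, in the way Donaldson \cite{Don} used it.

\subsection{Discussion and extensions}

If a support lies in a line, the array is a univariate polynomial. Its zeros can be regrouped or reflected, and uniqueness fails in general. Some genericity is also necessary. The function $\exp(z-z^{-1})$ has modulus one on the unit circle, and its $j$th Laurent coefficient is at most $1/|j|!$ in modulus. Its truncation to $|j|\le n$ is far from a single spike, yet their Fourier magnitudes agree to within $O(1/n!)$. Perturbing both arrays shows that the noise tolerance must shrink with $\sigma$.

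Our results have three limitations. The constants $C$ and $C'$ are large, and we make no claim about practical performance. Theorem~\ref{thm:sharp} determines the amplification of small noise, but leaves open whether efficient recovery persists up to $\eta=n^{-1/2-o(1)}$. Finally, we use all $L$ samples even when the arrays are sparse.

\subsection{Organization of the paper}

Section~\ref{sec:not} fixes notation, Section~\ref{sec:alg} gives the algorithm, and Section~\ref{sec:proof} proves both theorems.

\subsection{Notation}\label{sec:not}

The norms $\|p\|_1$ and $\|p\|_2$ are those of the coefficient array. We write $j\Lambda=\{-jn,\dots,jn\}^d$. The variable $\zeta$ ranges over $X=(\C/2\pi i\Z)^2$, with the maximum of the two coordinate distances as metric, and $z_i=\e^{\zeta_i}$. We put $X_R=\{|\Re\zeta_1|,|\Re\zeta_2|\le R\}$ and $Z_p=\{\zeta\in X:p(\zeta)=0\}$. A \emph{coordinate line} is a set $\{\zeta_1=c\}$ or $\{\zeta_2=c\}$, and $\partial$ is the derivative along it.

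\section{Algorithm}\label{sec:alg}

Let $M=8n^2+1$. Define a linear map $\phi=(\phi_1,\phi_2):\Z^d\to\Z^2$ by
\[
\phi_1(\alpha)=\sum_{i=0}^{d-1}M^i\alpha_i,\qquad \phi_2(\alpha)=\sum_{i=0}^{d-1}M^{di}\alpha_i .
\]
The map $\phi_1$ is injective on $2\Lambda$. If $a,b\in2\Lambda$ are linearly independent, then
\[
\det(\phi a,\phi b)=\sum_{i,j}M^{i+dj}(a_ib_j-b_ia_j)\ne0,
\]
because the exponents are distinct and the coefficients are less than $M$ in modulus and not all zero. So $\phi$ maps non-collinear subsets of $\Lambda$ to non-collinear sets. These are the only properties of $\phi$ that we need besides its polynomial size. For $d=2$ one may take $\phi_2(\alpha)=\alpha_1$ instead, and then \eqref{eq:program} has at most $2L$ complex unknowns.

Use $\phi$ to regard all arrays as arrays on $\Z^2$. Put $D=\max_{\alpha\in4\Lambda}\|\phi\alpha\|_1$ and $\ell_0=\{\zeta_2=1/D\}$.

\begin{enumerate}
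\item Compute the inverse discrete Fourier transform $\tilde f$ of $y$, indexed by $2\Lambda$. Let $\Delta$ be the convex hull of $\{\phi\alpha:|\tilde f_\alpha|>\tau\}$. Set the entries outside $\Delta$ to zero.
\item Compute the zeros $\tilde a_1,\dots,\tilde a_k$ of $\tilde f$ on $\ell_0$. Their $z_1$-coordinates $\tilde b_j$ are the roots of a univariate polynomial.
\item Solve \eqref{eq:program} to additive accuracy $\tau$.
\item Expand $\hat H(z)=\prod_{\Re\tilde r_j>0}(z-\tilde b_j)$. For $\alpha\in2\Lambda$, let $\hat h_\alpha$ be $\e^{-\phi_2(\alpha)/D}$ times the coefficient of $z^{\phi_1(\alpha)}$. Form $\hat m$ from the remaining roots in the same way.
\end{enumerate}
For fixed $d$, all sizes are polynomial in $n$. Root finding and second-order cone programming to $t$ bits then take time polynomial in $n$, $\log T$, $t$ and the input length.

For Theorem~\ref{thm:sharp}, we run these steps on $y/(4n^2)$ with $T=4n^3$, and then refine the result using the original data.
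\begin{enumerate}
\item[5.] Translate $\hat h,\hat m$ by $(-n,-n)$ and restrict them to $\Lambda$. Scale them to have equal norms, with their convolution the best fit to the data in least squares. For a large absolute constant $C_1$, minimize
\[
\|B\hat h\odot B\hat m+Bu\odot B\hat m+B\hat h\odot Bv-y\|_\infty+n^{-C_1}(\|u\|_2+\|v\|_2)
\]
over $u,v\in\C^\Lambda$. Return $\hat h+u$ and $\hat m+v$.
\end{enumerate}

\section{Proofs}\label{sec:proof}

We first show that the zero curve of each factor is connected in a bounded region, is quantitatively smooth, and does not run alongside the other curve. It follows that a small value of $\cR_f(P,Q)$ forces the residue to be nearly constant on each curve.

Until Section~\ref{sec:gauss}, $a\lesssim b$ means $a\le T^{O(1)}b$. We choose parameters $\gamma_0,R,\gamma,\nu,\tau$ in this order, each a fixed power of $T$. An implied exponent used in choosing a parameter depends only on $d$ and on the earlier choices. We write $g$ for either factor and $g^\circ$ for the other. Note that $h^*$ is $\sigma$-perturbed on $-\Omega_h$, and that
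\begin{equation}\label{eq:smallball}
\Pr(|g_\alpha-c|\le t)\le2t/\sigma\qquad(\alpha\in\Omega_g,\ c\in\C).
\end{equation}

For a set $\Omega$ in the $\ell_1$-ball of radius $D$, let $W_\Omega(\zeta)=\max_{\alpha\in\Omega}|\e^{\alpha\cdot\zeta}|$. If $p$ is supported in the convex hull of $\Omega$ and $\zeta'$ is within $1/D$ of $\zeta$, then
\begin{equation}\label{eq:local}
\e^{-1}\le \frac{W_\Omega(\zeta')}{W_\Omega(\zeta)}\le\e,\qquad
|\partial_1^i\partial_2^jp(\zeta')|\le\e D^{i+j}\|p\|_1W_\Omega(\zeta).
\end{equation}
Write $W_g=W_{\Omega_g}$, $\Delta_f=\operatorname{conv}(\Omega_h+\Omega_m)$ and $W=W_hW_m=W_{\Delta_f}$. Taylor's formula, \eqref{eq:local} and Rouch\'e's theorem give the following fact.

\begin{itemize}
\item[(R)] Let $p$ be supported in $\Delta_f$ with $\|p\|_1\lesssim1$. Suppose that $|\partial p|\gtrsim W$ and $|p|\le tW$ at a point $\zeta$ of a coordinate line. If $t$ is below a suitable $T^{-O(1)}$, then on this line $p$ has a simple zero at distance $\lesssim t$ from $\zeta$, and no other zero within some radius $\gtrsim1$.
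\end{itemize}

\subsection{Geometry of the zero curves}

\begin{lemma}[Connectedness]\label{lem:conn}
There are $\gamma_0\gtrsim1$ and $1\le R\lesssim1$ such that the following holds with probability at least $1-\delta/6$. We have $|g_\alpha|\ge\gamma_0$ on $\Omega_g$, and all zeros of $g$ on $\ell_0$ lie in one path component of $Z_g\cap X_R$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:smallball}. Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jou} says that if a morphism from a smooth irreducible complex variety to projective space has image of dimension at least two, then the preimage of a general hyperplane is irreducible and reduced. Since $\Omega_g$ is not collinear, this applies to the map given by its monomials. The real parts of the coefficients have a joint density given the imaginary parts. Hence $g$ is almost surely an irreducible Laurent polynomial.

Distinct points of $\Omega_g$ have distinct first coordinates. So, after removing a power of $z_1$, $g$ is a polynomial in $z_1$ of degree at most $D$, with nonzero constant term, whose nonzero coefficients are the monomials $g_\alpha z_2^{\alpha_2}$. Its discriminant is $\sum_jA_j(g)z_2^j$. Here the $A_j$ are integer polynomials of degree at most $2D$ in the $g_\alpha$, and $|A_j(g)|\le\exp(T^{O(1)})$. By irreducibility they are not all identically zero.

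If $A_j\not\equiv0$, then $|A_j(g)|\ge\gamma_0^{2DK}$ except with probability $4DK\gamma_0/\sigma$. To see this, factor $A_j$ in its last variable, use \eqref{eq:smallball} to keep that variable at distance $\gamma_0$ from the roots, and repeat with the leading coefficient. Apply this to the lowest and highest $j$ with $A_j\not\equiv0$, taking $\gamma_0$ small. By Cauchy's root bound, the finite set $Y\subset\C\setminus\{0\}$ of zeros of the discriminant lies in the interior of an annulus $\mathcal A=\{|\Re\zeta_2|\le R_0\}$, where $1\le R_0\lesssim1$.

Over $\C\setminus(\{0\}\cup Y)$, projection to $z_2$ makes $Z_g$ a covering space. This space is connected, being an irreducible curve with finitely many points removed. The base deformation retracts onto $\mathcal A\setminus Y$, so the part of $Z_g$ over $\mathcal A$ is path connected. On that part, Cauchy's bound gives $|\Re\zeta_1|\le DR_0+\log(2/\gamma_0)$.
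\end{proof}

\begin{lemma}[No thin necks]\label{lem:smooth}
There is $\gamma\gtrsim1$, $\gamma\le1$, such that with probability at least $1-\delta/6$,
\[
\max(|\partial_1g|,|\partial_2g|)\ge\gamma W_g\ \text{ on }Z_g\cap X_R,\qquad
|\partial_1g|\ge\gamma W_g\ \text{ on }Z_g\cap X_R\cap\ell_0 .
\]
\end{lemma}

\begin{proof}
Fix $\alpha\in\Omega_g$, and condition on all of $g$ except $t=\Re g_\alpha$. Write $\e^{-\alpha\cdot\zeta}g(\zeta)=t+F(\zeta)$, where $F$ does not depend on $t$. If the first inequality fails at a zero where $W_g=|\e^{\alpha\cdot\zeta}|$, then $t$ belongs to
\[
V=\{t\in[-1,1]:\ F(\zeta)=-t\text{ and }|\partial_1F(\zeta)|,|\partial_2F(\zeta)|\le\gamma\text{ for some }\zeta\in X_R\}.
\]
In terms of $t$ and the real and imaginary parts of $z_1,z_2$, these are $O(1)$ polynomial conditions of degree $O(D)$. For $t\in V$, let $\zeta(t)$ be the witness that is lexicographically least in those four coordinates. It exists by compactness, and the coordinates are semialgebraic in $t$.

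Remove the boundary points of $V$. Also remove the points near which one of $|z_i|$, $\Re z_i/|z_i|$, $\Im z_i/|z_i|$ fails to be a continuous monotone function of $t$. The removed set is finite, since semialgebraic functions are piecewise continuous and monotone. It is defined by a first-order formula with $O(1)$ variables and $O(1)$ polynomials of degree $O(D)$. By quantifier elimination \cite[Chapter 14]{BPR}, such a set is also defined without quantifiers by $D^{O(1)}$ polynomials of degree $D^{O(1)}$. So it has $D^{O(1)}$ points.

On each remaining interval, monotonicity shows that the path $\zeta(t)$ has length $O(R)$. Since $t=-F(\zeta(t))$ and $|\partial_iF|\le\gamma$ along the path, the interval has length $O(\gamma R)$. Hence $\Pr(t\in V)\le D^{O(1)}\gamma R/\sigma$. Sum over $\alpha$ and choose $\gamma$ small. The same argument, with $\zeta$ restricted to $\ell_0$ and only $\partial_1F$ constrained, gives the second inequality.
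\end{proof}

Set $\rho=\gamma/(250D^2K)$. On the event of Lemma~\ref{lem:smooth}, each $a\in Z_g\cap X_R$ has a \emph{chart}, defined as follows. Suppose $|\partial_1g(a)|\ge|\partial_2g(a)|$; otherwise exchange the coordinates. By \eqref{eq:local}, both derivatives vary by at most $|\partial_1g(a)|/10$ within distance $4\rho$ of $a$. By Rouch\'e's theorem,
\[
Z_g\cap\{|\zeta_1-a_1|<4\rho,\ |\zeta_2-a_2|<\rho\}
\]
is the graph of a holomorphic function of $\zeta_2$. On it, $|\partial_2g/\partial_1g|\le2$ and $|\partial_1g|\ge\gamma W_g/4$.

\begin{lemma}[Separation]\label{lem:sep}
There is $\nu\gtrsim1$ such that, outside an event of probability $\delta/6$, the events of Lemmas~\ref{lem:conn} and~\ref{lem:smooth} imply the following. The inequality $|g^\circ|\ge\nu W_{g^\circ}$ holds on $Z_g\cap\ell_0$. It also holds at some point of $Z_g$ within $\rho/8$ of each $a\in Z_g\cap X_R$.
\end{lemma}

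\begin{proof}
Fix a coordinate line $\ell=\{\zeta_i=c\}$ with $|\Re c|\ge\rho/100$. Call $\zeta\in\ell$ \emph{bad} if
\[
g(\zeta)=0,\qquad|\partial g(\zeta)|\ge\gamma W_g(\zeta)/4,\qquad|g^\circ(\zeta)|<\nu W_{g^\circ}(\zeta).
\]
We claim that, for small $\nu$, a bad point exists with probability $\lesssim\nu$.

Suppose the factors are independent. Given $g$, there are at most $D$ simple zeros on $\ell$. At each of them, apply \eqref{eq:smallball} to the coefficient of the largest monomial of $g^\circ$. This proves the claim.

Now suppose $g^\circ=g^*$. For $\omega\in\Omega_g$ put
\[
H_\omega=\e^{\omega\cdot\zeta}g^*-\e^{-\omega\cdot\zeta}g .
\]
This polynomial is supported in $\Delta_f$ and does not depend on $\Re g_\omega$. Let $\zeta$ be bad. Let $\alpha$ maximize and $\beta$ minimize $\omega\cdot\Re\zeta$ over $\Omega_g$, so that $W_g=|\e^{\alpha\cdot\zeta}|$ and $W_{g^*}=|\e^{-\beta\cdot\zeta}|$. Since $\Omega_g$ contains three non-collinear integer points, Cramer's rule gives
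\[
(\alpha-\beta)\cdot\Re\zeta\ge|\Re c|/(2D)\gtrsim1.
\]
At $\zeta$ we have $|H_\omega|\le\nu W$ and $|\partial H_\omega-G_\omega|\le D\nu W$, where $G_\omega=\e^{\omega\cdot\zeta}\partial g^*-\e^{-\omega\cdot\zeta}\partial g$. Moreover,
\[
\big|G_\beta-\e^{(\beta-\alpha)\cdot\zeta}G_\alpha\big|
=\big|\e^{-\beta\cdot\zeta}\partial g\big|\,\big|1-\e^{2(\beta-\alpha)\cdot\zeta}\big|\gtrsim W .
\]
So, for small $\nu$, we have $|\partial H_\omega(\zeta)|\gtrsim W$ for some $\omega\in\{\alpha,\beta\}$. By (R), $H_\omega$ has a simple zero $\zeta'\in\ell$ at distance $\lesssim\nu$ from $\zeta$. By \eqref{eq:local},
\[
|\e^{-\omega\cdot\zeta'}g(\zeta')|\lesssim\nu\quad\text{if }\omega=\alpha,\qquad
|\e^{\omega\cdot\zeta'}g^*(\zeta')|\lesssim\nu\quad\text{if }\omega=\beta .
\]
There are at most $D$ simple zeros of $H_\omega$ on $\ell$, and they do not depend on $\Re g_\omega$. At any one of them, each expression inside the absolute values is $\Re g_\omega$ plus a term that does not depend on it. A union bound over $\omega$ and these zeros proves the claim.

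Choose $T^{O(1)}$ values $c$ with $|\Re c|\ge\rho/100$, such that every point of $\C/2\pi i\Z$ with real part in $[-R,R]$ is within $\rho/16$ of one of them. For small $\nu$, with probability at least $1-\delta/6$, there is no bad point on $\ell_0$ or on any of the lines $\{\zeta_i=c\}$. The chart at $a$ meets one of these lines within $\rho/8$ of $a$, at a point where $|\partial g|\ge\gamma W_g/4$. This proves the lemma.
\end{proof}

\subsection{Residues and the proof of Theorem~\ref{thm:main}}

Assume the conclusions of Lemmas~\ref{lem:conn}--\ref{lem:sep} for both factors. This event has probability at least $1-\delta$ and does not involve $\xi$.

We use a standard consequence of Cartan's minimum modulus estimate \cite[Lecture 11]{Levin}. Let $\psi$ be holomorphic with $|\psi|\le1$ on the unit disc, and suppose $|\psi(t_0)|\ge\mu$ for some $|t_0|\le1/8$. Then $|\psi|\ge\mu^{C_0}$ on some circle $|t|=s$ with $s\in[1/4,1/2]$, where $C_0$ is an absolute constant.

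\begin{lemma}\label{lem:res}
Let $P,Q$ be supported in $\Delta_f$, and put $r=P/\partial_1f$. If $a,a'\in\ell_0$ are zeros of the same factor $g$, then
\[
|r(a)-r(a')|\lesssim\|\cR_f(P,Q)\|_1 .
\]
\end{lemma}

\begin{proof}
Write $E=\cR_f(P,Q)$ and $\kappa=\|E\|_1$. The array $E$ is supported in $2\Delta_f$, so $|E|,|\partial_iE|\lesssim\kappa W^2$. On $Z_g$ we have $\nabla f=g^\circ\nabla g$.

Take any $b\in Z_g\cap X_R$ and its chart. By symmetry, assume it is parametrized by $\zeta_2$. Apply Cartan's estimate to $g^\circ/(\e KW_{g^\circ}(b))$ on the chart, using Lemma~\ref{lem:sep}. We obtain a circle $\Gamma$ in the chart, centered at $b$ with radius in $[\rho/4,\rho/2]$, on which $|g^\circ|\gtrsim W_{g^\circ}$. Hence $|\partial_1f|\gtrsim W$ on $\Gamma$.

At points of $\Gamma$, $r$ is the residue of $P/f$ in the variable $\zeta_1$. Differentiate the residue integral in $\zeta_2$ and use \eqref{eq:ruppert}. The term $\partial_1(Q/f)$ has no residue, so along the chart
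\[
\frac{dr}{d\zeta_2}=\operatorname{Res}_{\zeta_1}\frac E{f^2}
=\frac{\partial_1E\,\partial_1f-E\,\partial_1^2f}{(\partial_1f)^3}.
\]
This is $\lesssim\kappa$ in modulus on $\Gamma$. So there is a constant $c(b)$ with $|P-c(b)\partial_1f|\lesssim\kappa W$ on $\Gamma$. On $Z_g$ we also have $E=Q\partial_1f-P\partial_2f$, which gives
\[
Q-c(b)\partial_2f=\frac E{\partial_1f}+\big(P-c(b)\partial_1f\big)\frac{\partial_2g}{\partial_1g}.
\]
This too is $\lesssim\kappa W$ on $\Gamma$. The maximum principle on the chart, together with \eqref{eq:local}, now yields
\begin{equation}\label{eq:patch}
\|(P,Q)(\zeta)-c(b)\nabla f(\zeta)\|\lesssim\kappa W(\zeta)\qquad\text{for all }\zeta\in Z_g\text{ within }\rho/4\text{ of }b .
\end{equation}

Suppose $b,b'\in Z_g\cap X_R$ are within $\rho/8$ of each other. Lemma~\ref{lem:sep} gives a point of $Z_g$ within $\rho/8$ of $b$ at which $\|\nabla f\|\gtrsim W$. There \eqref{eq:patch} holds for both $b$ and $b'$, so $|c(b)-c(b')|\lesssim\kappa$.

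By Lemma~\ref{lem:conn}, $a$ and $a'$ are joined by a chain of points of $Z_g\cap X_R$ with steps at most $\rho/8$. In a shortest chain, non-consecutive points are more than $\rho/8$ apart. Comparing volumes, it has $O(R^2\rho^{-4})\lesssim1$ points. Thus $|c(a)-c(a')|\lesssim\kappa$. Finally, $|\partial_1f|\ge\gamma\nu W$ at $a$ and $a'$, so \eqref{eq:patch} gives $|r(a)-c(a)|+|r(a')-c(a')|\lesssim\kappa$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:main}}]
Put $\eta=\|\xi\|_\infty\le\tau$. Parseval's identity gives $\|\tilde f-f\|_2\le\eta$. None of the implied exponents below depends on $C$, which we take large at the end.

\emph{Step 1.} At a vertex of $\Delta_f$, the coefficient of $f$ is a single product $h_\alpha m_\beta$, of modulus at least $\gamma_0^2>2\tau$. Outside $\Delta_f$ we have $|\tilde f_\alpha|\le\tau$. Hence $\Delta=\Delta_f$, and the truncation does not increase the error.

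\emph{Step 2.} Let $h$ and $m$ have $k_h$ and $k_m$ zeros on $\ell_0$. At each zero $a_j$ of $f$ on $\ell_0$ we have $|\partial_1f|\ge\gamma\nu W$. By (R), these $k=k_h+k_m\le D$ zeros are simple and $T^{-O(1)}$-separated, and $\tilde f$ has a zero $\tilde a_j$ at distance $\lesssim\eta$ from each. Since $\tilde f$ is supported in $\Delta$, it has no other zeros on $\ell_0$. By \eqref{eq:local}, every $P$ supported in $\Delta$ satisfies
\begin{equation}\label{eq:rclose}
|\tilde r_j-r(a_j)|\lesssim\tau\|P\|_1 .
\end{equation}

\emph{Step 3.} Exchanging names if necessary, let $a_1$ be a zero of $h$. Consider
\[
(P_0,Q_0)=2m\nabla h-2(k_h/k_m)\,h\nabla m .
\]
It satisfies $\cR_f(P_0,Q_0)=0$. Its residues are $2$ at the zeros of $h$, and all $k$ residues sum to zero. By \eqref{eq:rclose} it is feasible in \eqref{eq:program}. Since $\cR_f$ is linear in $f$, its objective value is $\lesssim\tau$.

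The computed solution $(P,Q)$ therefore has $\|P\|_1+\|Q\|_1\lesssim1$ and $\|\cR_{\tilde f}(P,Q)\|_1\lesssim\tau$. Hence $\|\cR_f(P,Q)\|_1\lesssim\tau$. By Lemma~\ref{lem:res} and \eqref{eq:rclose}, the numbers $\tilde r_j$ belonging to one factor differ by at most $1/(10k)$. The first constraint gives $\Re\tilde r_j\ge0.9$ at every zero of $h$. The second then gives $\Re\tilde r_j\le-0.4/k$ at some zero of $m$, and hence $\Re\tilde r_j<0$ at all of them. So the zeros are split correctly.

\emph{Step 4.} Let $H(z)=\prod(z-b_j)$, where $b_j$ runs over the $z_1$-coordinates of the zeros of $h$ on $\ell_0$. Choose $s\in[1,1+1/k]$ at distance at least $1/(4k^2)$ from every $|b_j|$. On the circle $|z|=s$ we have $|b_j|/|z-b_j|\le1+8k^2$. Since $|\tilde b_j-b_j|\lesssim\eta|b_j|$, it follows that $|\hat H/H-1|\lesssim\eta$ there. Parseval's identity and $s^k\le\e$ give $\|\hat H-H\|_2\lesssim\eta\|H\|_2$.

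Return to the original indices, and let $\beta$ minimize $\phi_1$ on $\Omega_h$. Applied to $H$, the rule in Step 4 returns exactly a multiple of $h(\cdot+\beta)$. Its weights lie in $[\e^{-1},\e]$. Thus $\dist(h,\hat h)\lesssim\eta$, and the same holds for $m$.
\end{proof}

\subsection{Gaussian images and the proof of Theorem~\ref{thm:sharp}}\label{sec:gauss}

We now take $h,m$ as in Theorem~\ref{thm:sharp} and use the original indices in $\Z^2$, without $\phi$. Thus $W=\exp(2n|\Re\zeta_1|+2n|\Re\zeta_2|)$. Fix a small $\eps>0$ and put $b=\lceil n^{1-\eps}\rceil$. Constants $c,C$ may depend on $\eps$, and ``with high probability'' means with probability tending to one.

Write $\|p\|_{\sup}$ for the maximum of $|p|$ on $\{\Re\zeta=0\}$. We use the standard Salem--Zygmund bound: if $p$ has $J$ independent standard Gaussian coefficients and exponents of size $O(n)$, then $\|p\|_{\sup}\le C\sqrt{J\log n}$ with probability at least $1-n^{-10}$.

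The first lemma shows that convolution with a short filter must push mass out of $\Lambda$.

\begin{lemma}\label{lem:edge}
With high probability, every $q$ supported in $[-b,b]^2$ satisfies
\[
\|(qh)|_{\Lambda^c}\|_2^2\ge cn\sum_{j\ne0}|q_j|^2 .
\]
\end{lemma}

\begin{proof}
Choose $k\ge n/(4b)$ intervals $I$ of $b$ integers whose $b$-neighborhoods are disjoint subsets of $[-n,n]$. The Hermitian forms
\[
A_I(q)=\sum_{\alpha_1>n,\ \alpha_2\in I}|(qh)_\alpha|^2
\]
are independent and involve only the $q_j$ with $j_1\ge1$. Each has mean $A(q)=b\sum_{j_1\ge1}j_1|q_j|^2$.

For dyadic $s$, the part of $q$ with $s\le j_1<2s$ enters $A_I$ through convolution with a block of $h$ of size at most $2s\times3b$. The Salem--Zygmund bound and the Cauchy--Schwarz inequality over $s$ give $A_I\preceq C(\log n)^2A$ with probability at least $1-n^{-9}$. Replace $A_I$ by zero when this fails. Since $\E A_I(q)^2\le2A(q)^2$, the truncated form has mean at least $A/2$.

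The matrix Chernoff inequality \cite{Tropp} states that a sum of independent $J\times J$ matrices with eigenvalues in $[0,\beta]$, whose mean is at least $\mu I$, is at least $\mu I/2$ except with probability $J\e^{-\mu/(8\beta)}$. Apply it in coordinates in which $A$ is the identity. Since $k\ge cn^\eps$, with high probability
\[
\sum_IA_I(q)\ge\frac k4A(q)\ge\frac n{16}\sum_{j_1\ge1}|q_j|^2\qquad\text{for all }q.
\]
Repeat for the other three sides of $\Lambda$ and add.
\end{proof}

\begin{lemma}\label{lem:lin}
With high probability, all $u,v\in\C^\Lambda$ satisfy
\[
\min_{\lambda\in\C}\|u-\lambda h\|_2\le n^{-1/2+O(\eps)}\,\|mu+hv\|_{\sup}.
\]
\end{lemma}

\begin{proof}
By homogeneity it suffices to assume $\|mu+hv\|_{\sup}\le n^2$ and prove the bound $n^{3/2+O(\eps)}$. The maximum principle in each variable gives $|mu+hv|\le n^2W$ on $X$. So
\begin{equation}\label{eq:uzero}
|u(a)|\le n^2W(a)/|m(a)|\qquad(a\in Z_h).
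\end{equation}
We show that $q=u/h$ is close to a short filter, and then apply Lemma~\ref{lem:edge}.

Work on the torus $\mathbb T=\{\Re\zeta_1=\Re\zeta_2=1/n\}$ with normalized measure. Almost surely $1/h\in L^1(\mathbb T)$. For polynomials with exponents of size $O(n)$, the $L^2(\mathbb T)$ norm is comparable to $\|\cdot\|_2$. Let $\chi$ be a smooth even function that equals one on $[-1/2,1/2]$ and is supported in $[-1,1]$. Let $\Pi_i$ be the Fourier multiplier $\chi(j_i/b)$ on $\mathbb T$. It is bounded on every $L^p(\mathbb T)$, uniformly in $n$.

\emph{High frequencies of $q$.} Almost surely, for almost every $\zeta_2$, the function $h(\cdot,\zeta_2)$ has $2n$ simple zeros $a$, none on $\mathbb T$. Partial fractions give
\[
q(\zeta)=\mathrm{const}(\zeta_2)+\sum_a\frac{u(a)}{\partial_1h(a)}\,\frac1{\e^{\zeta_1-a_1}-1}.
\]
Applying $I-\Pi_1$ to the last fraction gives $\pm\sum_{j\ge1}(1-\chi(j/b))\omega^j$, where $\omega=\e^{\mp(\zeta_1-a_1)}$ and $|\omega|<1$. Put $t_a=\min(1,|\zeta_1-a_1|)$, which is comparable to $|1-\omega|$. Summing by parts once and three times bounds the series by $Ct_a^{-1}(1+bt_a)^{-2}$. Let $\theta=2-\eps$. By \eqref{eq:uzero} and H\"older's inequality,
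\begin{equation}\label{eq:NS}
|(I-\Pi_1)q|\le CN^{1-1/\theta}S^{1/\theta},
\end{equation}
where
\[
N(\zeta)=\sum_a\frac1{(1+bt_a)^2},\qquad
S(\zeta)=\sum_a\frac1{(1+bt_a)^2}\Big(\frac{n^2W(a)}{t_a|m(a)\partial_1h(a)|}\Big)^\theta .
\]
Neither $N$ nor $S$ depends on $u$ or $v$.

For $\zeta\in\mathbb T$ we have $|h(\zeta_1+s,\zeta_2)|\le\|h\|_1\e^{2+n|s|}$. Put $Y=\log(\e^2\|h\|_1/|h(\zeta)|)$. By Jensen's formula, at most $C(nt+Y)$ zeros have $t_a\le t$. Summing over dyadic $t$ gives $N\le C(n/b+Y)$. Hence $\E N^k\le C_kn^{k\eps}$ for every fixed $k$.

To bound $S$, write $\Sigma(a)=\E|h(a)|^2=\E|m(a)|^2$ and $s=\Re a_1$. On the line in question $\Re a_2=1/n$, and we have three estimates.
\begin{itemize}
\item Summing the geometric series for $\Sigma$ gives
\[n^2W/\Sigma\le C(1+n\min(1,|s|))\le Cn^\eps(1+bt_a).\]
\item Given $h(a)=0$, the variance of $\partial_1h(a)$ is at most
\[\E|\partial_1h(a)-n\operatorname{sign}(s)h(a)|^2\le4n^2\e^{-2|s|}\Sigma .\]
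\item Given $h(a)=0$, the variance of $m(a)$ is at least $c\Sigma$. This is clear for independent factors. If $m=h^*$, then $|m(a)|=|h(-\bar a)|$. The correlation of $h(a)$ and $h(-\bar a)$ is $K/\Sigma$, which is at most $1-c$ because $\Re a_2=1/n$.
\end{itemize}
The Kac--Rice formula \cite[Chapter 6]{AW} gives
\[
\E S(\zeta)=\int\frac{(n^2W)^\theta}{t_a^\theta(1+bt_a)^2}\,
\frac{\E\big[\,|\partial_1h(a)|^{2-\theta}|m(a)|^{-\theta}\ \big|\ h(a)=0\big]}{\pi\Sigma}\,dA(a_1),
\]
where $dA$ is area on $\C/2\pi i\Z$. A complex Gaussian variable has finite negative moments of every order below two. So H\"older's inequality and the three estimates yield
\[
\E S(\zeta)\le Cn^{3\eps}\int t_a^{-\theta}\e^{-\eps|s|}\,dA(a_1)\le Cn^{3\eps}.
\]

By Markov's inequality, with high probability $\|S\|_{L^1}\le n^{4\eps}$ and $\|N\|_{L^k}\le n^{2\eps}$. Take $\theta'=2-2\eps$ and $k$ large. Then \eqref{eq:NS} and H\"older's inequality give $\|(I-\Pi_1)q\|_{L^{\theta'}}\le n^{O(\eps)}$. The same holds for $\Pi_2$. Hence the polynomial $q^\flat=\Pi_1\Pi_2q$, which is supported in $[-b,b]^2$, satisfies $\|q-q^\flat\|_{L^{\theta'}}\le n^{O(\eps)}$.

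\emph{Low frequencies of $q$.} With high probability $|h|\le n\log n$ on $\mathbb T$. So $p=u-q^\flat h=(q-q^\flat)h$ has $\|p\|_{L^{\theta'}}\le n^{1+O(\eps)}$. Its exponents lie in $2\Lambda$, and Nikolskii's inequality gives
\[
\|p\|_2\le Cn^{2/\theta'-1}\|p\|_{L^{\theta'}}\le n^{1+O(\eps)}.
\]
Outside $\Lambda$, the coefficients of $p$ are those of $-q^\flat h$. Let $\lambda$ be the constant coefficient of $q^\flat$. Lemma~\ref{lem:edge} gives $\|q^\flat-\lambda\|_2\le n^{1/2+O(\eps)}$. Therefore
\[
\|u-\lambda h\|_2\le\|p\|_2+Cn\log n\,\|q^\flat-\lambda\|_2\le n^{3/2+O(\eps)} .\qedhere
\]
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:sharp}}]
(a) With high probability, all real and imaginary parts of the entries are at most $n$ in modulus, and $\|h\|_2^2,\|m\|_2^2=(1+o(1))K$. Conditioned on the first event, $h/(2n)$ and $m/(2n)$ are $\sigma$-perturbed with $\sigma=1/(2n)$. Apply Theorem~\ref{thm:main} with $\delta=1/n$. The translation $\beta$ in its proof is $(-n,-n)$. So after the scaling in Step 5, and possibly an exchange, there is $c_*$ with $1/2\le|c_*|\le2$ and
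\[
\|\hat h-c_*h\|_2+\|\hat m-c_*^{-1}m\|_2\le n^{C_1}\eta .
\]
This fixes the absolute constant $C_1$. Take $C'$ much larger than $C_1$, so that every term quadratic in $\eta$ below is at most $K\eta$.

In Step 5, the choice $u=c_*h-\hat h$, $v=c_*^{-1}m-\hat m$ has objective value at most $3K\eta$. So the minimizer $(u,v)$ has residual at most $3K\eta$, and $\|u\|_2+\|v\|_2\le3Kn^{C_1}\eta$. Put $u'=(\hat h+u)/c_*-h$ and $v'=c_*(\hat m+v)-m$. Accounting for the noise and for the two quadratic terms $Bu\odot Bv$ and $Bu'\odot Bv'$, we get
\[
\|Bm\odot Bu'+Bh\odot Bv'\|_\infty\le6K\eta .
\]
Trigonometric interpolation from the grid has Lebesgue constant $O(\log^2n)$, so $\|mu'+hv'\|_{\sup}\le CK\eta\log^2n$. Lemma~\ref{lem:lin} gives $\lambda$ with $\|u'-\lambda h\|_2\le n^{3/2+O(\eps)}\eta$, and $|\lambda|=o(1)$ because $\|u'\|_2=o(1)$. Dividing by $\|h\|_2$ shows that $\dist(h,\hat h+u)\le n^{1/2+O(\eps)}\eta$. The same holds for $m$. Rescaling $\eps$ proves (a).

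(b) Let $q=i(z_1+z_1^{-1})$, $u=(qh)|_\Lambda$ and $v=-(qm)|_\Lambda$. Since $q^*=-q$, we have $v=u^*$ when $m=h^*$. Also
\[
mu+hv=h\cdot(qm)|_{\Lambda^c}-m\cdot(qh)|_{\Lambda^c}.
\]
Each array restricted to $\Lambda^c$ consists of $2(2n+1)$ independent standard Gaussian entries. So with high probability $\|mu+hv\|_{\sup}\le Cn^{3/2}\log n$. Put $t=n^{1/2-\eps}\eta$, $h'=h+tu$ and $m'=m+tv$. For large $n$, the data change by at most $Ctn^{3/2}\log n+t^2n^{O(1)}\le K\eta$.

By concentration of Gaussian quadratic forms, with high probability $\|u\|_2^2=(2+o(1))K$. Likewise $h$ has inner product $o(K)$ with $u$, with every nontrivial translate of $h$, and with every translate of $m$. Hence $\dist(h,h')=(\sqrt2+o(1))\,t$ and $\dist(h,m')=1-o(1)$.
\end{proof}

\end{document}
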